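\documentclass[12pt,english,a4paper]{smfart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{lmodern}
\usepackage{smfthm}
\usepackage[headings]{fullpage}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\O}{\mathcal{O}}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\Tr}{\mathrm{R}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\wotimes}{\mathbin{\widehat{\otimes}}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{Finiteness of \'etale covers for proper $p$-adic rigid spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a proper rigid analytic space over a complete algebraically closed extension of $\Qp$ has only finitely many \'etale covers of each degree, and that the \'etale fundamental group is constant in smooth proper families. No algebraicity is assumed, and nothing is assumed about the reduction. These results extend theorems of Lang--Serre and of Grothendieck to rigid spaces, and they are the nonabelian counterparts of the finiteness theorems of Scholze and of Scholze--Weinstein. The main step is a descent of almost purity by Tate's normalized traces, with constants that do not depend on the cover.
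\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Throughout, $C$ denotes a complete algebraically closed extension of $\Qp$, with ring of integers $\O_C$ and residue field $k$. For a rigid analytic space $X$ over $C$ and a finite group $G$, we write $H^1(X,G)$ for the set of isomorphism classes of \'etale $G$-torsors on $X$. When $X$ is connected, this is the set of conjugacy classes of continuous homomorphisms from the \'etale fundamental group $\pi_1(X)$ to $G$.

For projective algebraic varieties, Lang and Serre \cite{LS57} proved that there are finitely many unramified covers of each degree. Grothendieck \cite[Exp.~X]{SGA1} then showed that the fundamental group of a proper variety is topologically finitely generated, and that in characteristic zero it does not change in a smooth proper family. The same statements hold for compact complex manifolds, for topological reasons. Neither approach applies to proper rigid spaces. Such a space need not contain any proper curve, and there is no local finiteness to start from: over $C$, a closed disc already has infinitely many cyclic covers of degree $p$.

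With abelian coefficients the situation is well understood. The finiteness of \'etale cohomology, and its local constancy in smooth proper families, are due to Huber \cite{Hub96} for coefficients of order prime to $p$. For $p$-torsion coefficients they are due to Scholze \cite{Sch13} and to Scholze and Weinstein \cite[Theorem 10.5.1]{SW20}, and they rest on $p$-adic Hodge theory. By d\'evissage, $H^1(X,G)$ is therefore finite when $X$ is smooth and proper and $G$ is solvable. In another direction, Achinger, H\"ubner, Lara and Stix \cite{AHLS} proved that the tame fundamental group of a quasi-compact and quasi-separated rigid space over $C$ is topologically finitely generated. These results say nothing about wildly ramified covers with nonabelian simple group, and to our knowledge the analogue of the Lang--Serre theorem has remained open. Our first result establishes it.

\begin{theo}\label{theo finite}
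Let $X$ be a proper rigid space over $C$. For every finite group $G$, the set $H^1(X,G)$ is finite. In particular, $X$ has finitely many finite \'etale covers of each degree, up to isomorphism.
\end{theo}

In other words, $\pi_1(X)$ is a \emph{small} profinite group when $X$ is connected. Our second result is the analogue of Grothendieck's theorem on families.

\begin{theo}\label{theo families}
Let $f:X\to S$ be a smooth proper morphism of rigid spaces over $C$.
\begin{enumerate}
\item For every finite group $G$, the \'etale sheaf of sets $R^1f_*G$ is locally constant. Its stalk at a geometric point $\bar s$ is the finite set $H^1(X_{\bar s},G)$.
\item If $S$ and the geometric fibres of $f$ are connected, then the profinite groups $\pi_1(X_{\bar s})$ are all isomorphic.
\end{enumerate}
\end{theo}

It follows that $\pi_1(X)$ is topologically finitely presented as soon as $X$ can be deformed to an algebraic variety (Corollary \ref{coro algebraic}). We do not prove that $\pi_1(X)$ is topologically finitely generated for every proper $X$; see Remark \ref{rema limits}.

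As in \cite{LS57}, we show that covers of given degree are rigid and that they fit in a bounded family. Rigidity is easy. Boundedness is the real difficulty, since there is no polarization with which to measure a cover. We obtain it from the following estimate. Here a \emph{toric affinoid} is an affinoid mapping to a torus by a composite of rational open immersions and finite \'etale maps, and $\norm{\cdot}$ is the spectral norm.

\begin{theo}\label{theo intro uniform}
Let $U$ be a toric affinoid of dimension $d$ over $C$ and let $G$ be a group of order $n$. There is a constant $c$ such that every $G$-torsor $Y\to U$ carries functions $x_1,\dots,x_{n+d}$ and $y_1,\dots,y_{n+d}$ with $\norm{x_i},\norm{y_i}\le c$ and
\[
\sum_{i=1}^{n+d}\sigma(x_i)\,y_i=\delta_{\sigma,1}\qquad\text{for all }\sigma\in G.
\]
\end{theo}

For a single torsor, such an identity only says that $Y\to U$ is Galois. The content of the theorem is that neither the number of terms nor their size depends on $Y$. Over the perfectoid toric cover of $U$, the almost purity theorem \cite{Fal02,Sch12,KL15} provides functions of controlled size. We bring them down to $Y$ with Tate's normalized traces \cite{Tat67}. The constants in Tate--Sen theory usually depend on the cover. We remove this dependence by computing the traces on small polydiscs, over which all covers of degree $n$ split.

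Theorem \ref{theo intro uniform} allows us to treat all the $G$-torsors on $X$ at once, as one torsor with coefficients in a large Banach algebra of bounded sequences. Properness enters here, through the shrinking of charts used by Cartan--Serre and by Kiehl \cite{Kie67}. This torsor is then defined over an affinoid algebra, which is the bounded family we are looking for.

\subsection*{Conventions}
Rigid spaces are regarded as adic spaces. Properness is meant in the sense of Kiehl, which agrees with that of Huber and of Berkovich \cite{Tem00}. Torsors are not assumed to be connected. A geometric point of $S$ is a map $\bar s:\Spa(C',C'^+)\to S$, where $C'$ is a completed algebraic closure of the residue field of a point of $S$, and $X_{\bar s}$ denotes the corresponding rigid space over $C'$. We use freely that the spectral norm defines the topology of a reduced affinoid algebra and of a perfectoid algebra.

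\section{Banach algebras and Galois algebras}

We collect here the facts on Galois algebras and on norms that will be needed later.

\subsection{Galois algebras and completed direct limits}

Let $G$ be a finite group and let $A$ be a ring. An $A$-algebra $B$ with an action of $G$ is \emph{$G$-Galois} if $\Spec B\to\Spec A$ is a $G$-torsor. This notion is stable under base change, and an equivariant homomorphism between two $G$-Galois $A$-algebras is an isomorphism. The $G$-torsors on an affinoid $U$ correspond to the $G$-Galois $\O(U)$-algebras.

\begin{lemm}\label{lemm CHR}
Let $G$ act on a ring $B$. If there are finitely many $x_i,y_i\in B$ such that $\sum_i\sigma(x_i)y_i=\delta_{\sigma,1}$ for all $\sigma\in G$, then $B$ is $G$-Galois over $B^G$.
\end{lemm}
\begin{proof}
See \cite[Theorem 1.3]{CHR65}.
\end{proof}

Let $(\Lambda_\mu)$ be a filtered system of Banach algebras whose transition maps do not increase norms. Its \emph{completed direct limit} is the completion of $\varinjlim\Lambda_\mu$ for the infimum of the norms. This construction commutes with completed tensor products.

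\begin{prop}\label{prop limit}
If $\Lambda$ is the completed direct limit of $(\Lambda_\mu)$, then the category of finite \'etale $\Lambda$-algebras is the direct limit of the categories of finite \'etale $\Lambda_\mu$-algebras.
\end{prop}
\begin{proof}
By \cite[Proposition 2.6.8]{KL15}, base change from $\varinjlim\Lambda_\mu$ to $\Lambda$ is an equivalence on finite \'etale algebras. These algebras are finitely presented, whence the claim.
\end{proof}

Now let $S$ be an affinoid with ring $A$, let $X$ be a separated rigid space over $S$, and let $(V_i)$ be a finite affinoid cover of $X$. For a nonempty set $I$ of indices, $V_I=\bigcap_{i\in I}V_i$ is affinoid.

\begin{defi}
Let $\Lambda$ be a Banach $A$-algebra. A \emph{$G$-torsor on $X_\Lambda$} is a collection of $G$-Galois algebras $B_I$ over the rings $\O(V_I)\wotimes_A\Lambda$, together with a transitive system of equivariant homomorphisms $B_I\to B_J$, for $I\subset J$, lying over the restriction maps.
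\end{defi}

If $\Lambda$ is an affinoid algebra or a complete field, this is the same as a torsor on the rigid space deduced from $X$ by base change. Since the definition involves finitely many objects, maps and identities, Proposition \ref{prop limit} has the following consequence.

\begin{coro}\label{coro spread}
Let $\Lambda$ be the completed direct limit of a system of affinoid $A$-algebras $\Lambda_\mu$. The category of $G$-torsors on $X_\Lambda$ is the direct limit of the categories of $G$-torsors on $X\times_S\Spa\Lambda_\mu$.
\end{coro}

\subsection{Norms on the fibres of a smooth morphism}

The next lemma is only needed for families. When $S$ is a point, it follows from the open mapping theorem. We write $z$ for a finite tuple of variables.

\begin{lemm}\label{lemm lifts}
Let $U\to S$ be a smooth morphism of affinoids, let $A=\O(S)$, and write $\O(U)=A\langle z\rangle/(F_1,\dots,F_l)$. There is a constant $c$ such that the following holds for every $s\in S(C)$.
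\begin{enumerate}
\item Every $h\in\O(U_s)$ is the image of some $H\in C\langle z\rangle$ with $\norm{H}\le c\norm{h}$.
\item Every $H\in C\langle z\rangle$ whose image in $\O(U_s)$ is zero can be written $H=\sum_jF_{j,s}H_j$ with $H_j\in C\langle z\rangle$ and $\norm{H_j}\le c\norm{H}$.
\end{enumerate}
\end{lemm}
\begin{proof}
Choose an admissible formal model $\mathfrak S=\Spf A_0$ of $S$ and scale the $F_j$ so that they lie in $A_0\langle z\rangle$. Let $\mathfrak U$ be the model of $U$ defined by the $p$-saturation of the ideal $(F_1,\dots,F_l)$.

For (1) we use the reduced fibre theorem \cite[Theorem 2.1]{BLR95}. It provides a quasi-compact admissible formal scheme $\mathfrak S'\to\mathfrak S$, \'etale and surjective on generic fibres, and a finite morphism $\mathfrak U'\to\mathfrak U\times_{\mathfrak S}\mathfrak S'$ which is an isomorphism on generic fibres, such that $\mathfrak U'\to\mathfrak S'$ is flat with geometrically reduced fibres. Cover $\mathfrak S'$ by finitely many affine opens $\Spf A_0'$. Over each of them, $\mathfrak U'=\Spf E$, and the cokernel of $A_0'\langle z\rangle\to E$ is a finitely generated module which vanishes after inverting $p$. A single power $p^a$ kills all these cokernels. A point $s\in S(C)$ lifts to some $A_0'\to\O_C$. The base change of $E$ along this map is a flat model of $\O(U_s)$ with reduced special fibre, so it is the ring of elements of spectral norm at most $1$. Its multiple by $p^a$ thus lies in the image of $\O_C\langle z\rangle$, which gives (1).

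For (2) we use the flattening theorem \cite[Theorem 5.2]{BL93}: there is an admissible blow-up of $\mathfrak S$ over which the strict transform of $\mathfrak U$ is flat. Cover this blow-up by finitely many affine opens $\Spf A_0'$. Over each of them, the strict transform is defined by the $p$-saturation $J$ of $(F_1,\dots,F_l)$ in $A_0'\langle z\rangle$. The ideal $J$ is finitely generated, so $p^aJ\subset(F_1,\dots,F_l)$ for some $a$. A point $s\in S(C)$ extends to some $A_0'\to\O_C$. By flatness, $\O_C\langle z\rangle/J_s$ has no $p$-torsion. Hence every $H\in\O_C\langle z\rangle$ which vanishes in $\O(U_s)$ lies in $J_s$, and $p^aH\in\sum_jF_{j,s}\O_C\langle z\rangle$.
\end{proof}

\section{Toric affinoids and normalized traces}

\subsection{Covers of polydiscs}

Let $\B^d(r)$ be the closed polydisc of radius $r$ centred at the origin. In dimension one, the following statement goes back to Dwork and Robba \cite{DR79}; see also \cite{Lut93}. We give a proof, by Dwork's method of generic discs.

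\begin{prop}\label{prop split}
For every $n\ge1$ there is $\theta(n)\in|C^\times|$ with $\theta(n)<1$ such that every finite \'etale cover of $\B^d(1)$ of degree at most $n$ is totally split over $\B^d(\theta(n))$.
\end{prop}
\begin{proof}
Put $\varepsilon=|p|^{p/(p-1)}$ and $a=v_p(n!)$. We show that any $\theta(n)<\varepsilon^a$ works. Passing to the associated torsor under a symmetric group, it suffices to find a section over $\B^d(\theta(n))$ of a $G$-torsor $Y\to\B^d(1)$, where $|G|$ divides $n!$.

The partial derivatives on $\B^d(1)$ extend uniquely to $\O(Y)$. Write $D_\nu=\partial^\nu/\nu!$. The Taylor expansion $\tau(b)=\sum_\nu D_\nu(b)z^\nu$ is a ring homomorphism $\O(Y)\to\O(Y)[\![z]\!]$. We claim that
\begin{equation}\label{eq Taylor}
\norm{D_\nu b}\le\varepsilon^{-a|\nu|}\norm{b}\qquad\text{for all }b\in\O(Y).
\end{equation}
Granting this, choose $y\in Y(C)$ above the origin. Then $b\mapsto\sum_\nu(D_\nu b)(y)z^\nu$ is the required section.

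Let $H$ be the completion of the fraction field of $\O(\B^d(1))$ for the Gauss norm. The algebra $\O(Y)\otimes H$ is a product of fields $L$, each Galois over $H$ with group contained in $G$. The spectral norm of $b$ is the maximum of its absolute values in these fields, because both quantities are computed from the characteristic polynomial of $b$ by the same formula. For a nonzero $f\in\O(\B^d(1))$, the series $\tau(f)/f$ lies in the multiplicative group $1+(z)\O_H[\![z]\!]$. So $\tau$ extends to $H$ and maps $\O_H$ into $\O_H[\![z]\!]$. It then extends uniquely to each $L$, compatibly with $\O(Y)\to L$.

Say that a field $E$ with $H\subset E\subset L$ has property $(r)$ if the series in $\tau(E)$ converge on the open polydisc of radius $r$. In that case $\tau(f)$ is an invertible analytic function for every $f\in E^\times$, so its constant term dominates:
\begin{equation}\label{eq dominant}
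|D_\nu f|\,r^{|\nu|}\le|f|\qquad\text{for all }f\in E.
\end{equation}
Thus \eqref{eq Taylor} will follow if $L$ has property $(\varepsilon^a)$.

The maximal unramified subextension $E_0$ of $L/H$ has property $(1)$. Indeed $\O_{E_0}$ is \'etale over $\O_H$, so $\tau$ maps it into $\O_{E_0}[\![z]\!]$. As the value group of $H$ is divisible, $\mathrm{Gal}(L/E_0)$ is a $p$-group. Hence $L$ is obtained from $E_0$ by at most $a$ extractions of $p$-th roots. Suppose that $E$ has property $(r)$, and let $f\in E^\times$ and $u=\tau(f)/f$. By \eqref{eq dominant}, $u-1$ has norm at most $r'/r$ on the polydisc of radius $r'<r$. The binomial series for $u^{1/p}$ therefore converges when $r'<\varepsilon r$. Since $\tau(f^{1/p})=f^{1/p}u^{1/p}$, the field $E(f^{1/p})$ has property $(\varepsilon r)$. The claim follows by induction.
\end{proof}

\subsection{Toric affinoids}

Let $\T^d=\Spa C\langle T_1^{\pm1},\dots,T_d^{\pm1}\rangle$. For $t\in\T^d(C)$ and $\rho\in|C^\times|$ with $\rho<1$, let $D(t,\rho)\subset\T^d$ be the closed polydisc of centre $t$ and radius $\rho$.

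\begin{defi}
A \emph{toric affinoid} over an affinoid $S$ is an affinoid $U$ together with a morphism $U\to\T^d\times S$ which is a composite of rational open immersions and finite \'etale maps.

A toric affinoid $U$ over $C$ \emph{has radius at least $\rho$} if, for every $u\in U(C)$ with image $t\in\T^d(C)$, the map $U\to\T^d$ has a section over $D(t,\rho)$ which sends $t$ to $u$.
\end{defi}

\begin{lemm}\label{lemm radius}
\begin{enumerate}
\item Let $U$ be a toric affinoid over $C$ of radius at least $\rho$. A finite \'etale cover of $U$ of degree at most $n$ is a toric affinoid of radius at least $\theta(n)\rho$.
\item Let $U$ be a toric affinoid over $S$. There is $\rho$ such that $U_s$ has radius at least $\rho$ for all $s\in S(C)$.
\end{enumerate}
\end{lemm}
\begin{proof}
For (1), pull the cover back along the given sections and apply Proposition \ref{prop split}.

Assertion (2) holds for $\T^d\times S$, and by (1) it passes to finite \'etale covers. Suppose that it holds for $W$, with radius $\rho$, and let $W'=\{|f_1|,\dots,|f_m|\le|g|\}$ be a rational subset of $W$. Choose $\gamma>0$ such that $|g|\ge\gamma$ on $W'$, and let $M$ bound the $f_i$ and $g$ on $W$. Let $h:D(t,\rho)\to W_s$ be a section with $h(t)\in W'$. On $D(t,\rho')$, each of the functions $f_i\circ h$ and $g\circ h$ differs from its value at $t$ by at most $M\rho'/\rho$. If $M\rho'/\rho<\gamma$, then $h$ maps $D(t,\rho')$ into $W'$.
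\end{proof}

For affinoids $V\subset U$ over $S$, we write $V\Subset_SU$ if there is a surjection $\O(S)\langle z\rangle\to\O(U)$ for which the variables $z$ have spectral norm less than $1$ on $V$. When $S$ is a point, the following lemma is close to \cite[Lemma 5.3]{Sch13}.

\begin{lemm}\label{lemm charts}
Let $X\to S$ be smooth and proper, with $S$ affinoid. There are finitely many open affinoids $V_i\Subset_SU_i$ of $X$ such that the $V_i$ cover $X$ and the $U_i$ are toric over $S$.
\end{lemm}
\begin{proof}
We work with the associated Berkovich spaces. The space $X$ is compact and good, and it has no boundary over $S$. Hence $X\to S$ is smooth in the sense of Berkovich \cite[Corollary 5.4.8]{Duc18}: each point $x$ has an open neighbourhood with an \'etale map $g$ to an affine space over $S$. Replacing the coordinates $g_j$ by $1+p^ag_j$ with $a$ large, and shrinking the neighbourhood, we may assume that $g$ takes its values in $\T^d\times S$.

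An \'etale map of Berkovich spaces restricts to a finite \'etale map from an open neighbourhood of $x$ to an open neighbourhood of $g(x)$ \cite[\S\S3.1, 3.3]{Ber93}. Inside the latter, choose a rational subset of $\T^d\times S$ which is a neighbourhood of $g(x)$, and let $U$ be its preimage. Then $U$ is a toric affinoid and a neighbourhood of $x$. Since $X$ has no boundary over $S$, the point $x$ lies in the relative interior of $U$ over $S$. So it has an affinoid neighbourhood $V\Subset_SU$ \cite[\S2.5]{Ber90}. We conclude by compactness.
\end{proof}

\subsection{Normalized traces}

Let $U$ be a toric affinoid over $C$. We set
\[
\widetilde\O(U)=\O(U)\wotimes_{C\langle T^{\pm1}\rangle}C\langle T^{\pm1/p^\infty}\rangle .
\]
This algebra is perfectoid, because rational localizations and finite \'etale extensions of perfectoid algebras are perfectoid \cite[Theorems 6.3 and 7.9]{Sch12}. As a Banach $\O(U)$-module, it is the completed direct sum of the $\O(U)T^a$, for $a\in(\Z[1/p]\cap[0,1))^d$. \emph{Tate's normalized trace}
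\[
\Tr:\widetilde\O(U)\longrightarrow\O(U)
\]
is the projection onto the summand $a=0$. It is continuous and $\O(U)$-linear, and it commutes with pullback along any morphism of toric affinoids over $\T^d$.

\begin{prop}\label{prop trace}
There is a constant $\kappa=\kappa(d,\rho)\ge1$ such that $\norm{\Tr(f)}\le\kappa\norm{f}$ for every toric affinoid $U$ of dimension $d$ and radius at least $\rho$, and every $f\in\widetilde\O(U)$.
\end{prop}
\begin{proof}
Let $\kappa$ be the operator norm of $\Tr$, for the spectral norms, on the single toric affinoid $D(1,\rho)$. Translation by a point $t\in\T^d(C)$, together with a choice of compatible $p$-power roots of its coordinates, shows that $\Tr$ has the same norm on $D(t,\rho)$.

Let $u\in U(C)$, and let $h:D(t,\rho)\to U$ be a section with $h(t)=u$. Then
\[
|\Tr(f)(u)|=|\Tr(h^*f)(t)|\le\kappa\norm{h^*f}\le\kappa\norm{f}.
\]
It remains to take the supremum over $u$.
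\end{proof}

A first consequence is a uniform corona theorem. For polydiscs, the nonarchimedean corona problem was solved by Bartenwerfer \cite{Bar80}.

\begin{coro}\label{coro corona}
Fix $d$, $\rho$, an integer $q\ge1$ and real numbers $M\ge\delta>0$. There is a constant $c$ with the following property. Let $U$ be a toric affinoid of dimension $d$ and radius at least $\rho$, and let $f_1,\dots,f_q\in\O(U)$ satisfy
\[
\delta\le\max_i|f_i(u)|\le M\qquad\text{for all }u\in U(C).
\]
Then $\sum_if_ig_i=1$ for some $g_i\in\O(U)$ with $\norm{g_i}\le c$.
\end{coro}
\begin{proof}
After scaling we may assume that $M\le1$. Choose $b\in C$ with $0<|b|\le\delta$. The finitely many rational subsets $\{|b|\le|f_i|\}$ cover $U(C)$, so they cover $U$.

Let $\widetilde U=\Spa(\widetilde\O(U),\widetilde\O(U)^\circ)$, and let $\mathcal K$ be the Koszul complex of $f_1,\dots,f_q$ on the sheaf $\O^+_{\widetilde U}$, placed in degrees $-q,\dots,0$. Locally on $\widetilde U$, the element $b$ is a multiple of one of the $f_i$ in $\O^+$. So $b$ kills the cohomology sheaves of $\mathcal K$, and $b^{q+1}$ kills the hypercohomology group $H^0(\widetilde U,\mathcal K)$. The groups $H^j(\widetilde U,\O^+)$ are almost zero for $j>0$ \cite[Theorem 6.3]{Sch12}. Hence the natural map
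\[
\widetilde\O(U)^\circ/(f_1,\dots,f_q)\longrightarrow H^0(\widetilde U,\mathcal K)
\]
is an almost isomorphism, and $pb^{q+1}=\sum_if_ih_i$ for some $h_i\in\widetilde\O(U)^\circ$. By Proposition \ref{prop trace}, the functions $g_i=p^{-1}b^{-q-1}\Tr(h_i)$ have the required properties.
\end{proof}

\section{Uniform descent of almost purity}

We now prove Theorem \ref{theo intro uniform}, keeping track of what the constant depends on. By Lemma \ref{lemm radius}, every toric affinoid has radius at least $\rho$ for some $\rho$.

\begin{theo}\label{theo uniform}
Fix $d$, $n$ and $\rho$. There is a constant $c$ with the following property. Let $U$ be a toric affinoid of dimension $d$ and radius at least $\rho$, let $G$ be a group of order $n$, and let $Y\to U$ be a $G$-torsor. Then there are $x_i,y_i\in\O(Y)$, for $1\le i\le n+d$, such that $\norm{x_i},\norm{y_i}\le c$ and $\sum_i\sigma(x_i)y_i=\delta_{\sigma,1}$ for all $\sigma\in G$.
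\end{theo}

We keep these notations for the whole section. By Lemma \ref{lemm radius}, $Y$ is a toric affinoid of radius at least $\theta(n)\rho$. Put
\[
\kappa=\kappa(d,\theta(n)\rho)\qquad\text{and}\qquad\delta=(|p|/\kappa)^n .
\]
These numbers depend only on $d$, $n$ and $\rho$. To a tuple $x=(x_1,\dots,x_m)$ of functions on $Y$ we attach the $n\times m$ matrix $P_x=(\sigma(x_i))_{\sigma,i}$. We say that $x$ is \emph{separating} if $\norm{x_i}\le\kappa$ for all $i$ and if, at every point $w\in Y(C)$, some $n\times n$ minor of $P_x(w)$ has absolute value at least $\delta$.

\begin{lemm}\label{lemm separating}
There is a separating tuple.
\end{lemm}
\begin{proof}
The algebra $\widetilde\O(Y)=\O(Y)\otimes_{\O(U)}\widetilde\O(U)$ is $G$-Galois over $\widetilde\O(U)$. By almost purity \cite[Theorem 7.9]{Sch12}, $\widetilde\O(Y)^\circ$ is almost finite \'etale over $\widetilde\O(U)^\circ$. In particular, $p$ times the diagonal idempotent of $\widetilde\O(Y)\otimes_{\widetilde\O(U)}\widetilde\O(Y)$ is a finite sum $\sum_j\xi_j\otimes\eta_j$ with $\xi_j,\eta_j\in\widetilde\O(Y)^\circ$. This means that $\sum_j\sigma(\xi_j)\eta_j=p\,\delta_{\sigma,1}$ for all $\sigma$.

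Replace each $\xi_j$ by a close enough approximation of the form $\sum_ax_{j,a}T^a$, where the sum is finite and $x_{j,a}\in\O(Y)$. We may then still assume that $\norm{\xi_j}\le1$, and that
\[
\Bigl\lVert\sum_{j,a}\sigma(x_{j,a})T^a\eta_j-p\,\delta_{\sigma,1}\Bigr\rVert<|p|/\kappa\qquad\text{for all }\sigma\in G.
\]
We have $x_{j,a}=\Tr(T^{-a}\xi_j)$, so $\norm{x_{j,a}}\le\kappa$ by Proposition \ref{prop trace}. Similarly, the functions $y_{j,a}=p^{-1}\Tr(T^a\eta_j)$ have norm at most $\kappa/|p|$. Applying the $\O(Y)$-linear map $p^{-1}\Tr$ gives
\[
\Bigl\lVert\sum_{j,a}\sigma(x_{j,a})y_{j,a}-\delta_{\sigma,1}\Bigr\rVert<1 .
\]
Let $x=(x_{j,a})$ and $y=(y_{j,a})$. Since $G$ acts by isometries, all the entries of $P_x\,{}^tP_y-1$ have norm less than $1$. So the determinant of $P_x\,{}^tP_y$ has absolute value $1$ at every point of $Y$. The $n\times n$ minors of $P_y$ have norm at most $\delta^{-1}$, and the Cauchy--Binet formula shows that $x$ is separating.
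\end{proof}

The length of this tuple is not under control. We shorten it by the general position argument that bounds the number of generators of a vector bundle, carried out on the special fibre of a model.

\begin{lemm}\label{lemm short}
There is a separating tuple of length $n+d$.
\end{lemm}
\begin{proof}
Let $x$ be a separating tuple of length $m$. If $m\le n+d$ we add zeros, so assume that $m>n+d$. The row space of $P_x$ defines a morphism from $Y$ to the Grassmannian $\mathrm{Gr}$ of $n$-dimensional subspaces of $C^m$. By Raynaud's theory, this morphism extends to a morphism from some admissible formal model $\mathfrak Y$ of $Y$ to the $p$-adic completion of $\mathrm{Gr}_{\O_C}$. The special fibre of $\mathfrak Y$ is of finite type over $k$ and has dimension at most $d$. Hence the reductions of the row spaces of the matrices $P_x(w)$, for $w\in Y(C)$, all belong to a closed subset $Z\subset\mathrm{Gr}_k$ of dimension at most $d$.

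The projective subspaces parametrized by $Z$ sweep out a closed subset of $\mathbf P^{m-1}_k$ of dimension at most $n+d-1$. A general linear subspace of codimension $n+d$ does not meet it. So there is an $m\times(n+d)$ matrix $N$ over $\O_C$ whose reduction, acting on row vectors, is injective on every subspace in $Z$.

Put $x'=xN$. Its entries have norm at most $\kappa$, and $P_{x'}=P_xN$. For $w\in Y(C)$, write $P_x(w)=gP_0$, where $g\in\mathrm{GL}_n(C)$ and where $P_0$ has entries in $\O_C$ and a reduction of rank $n$. By the choice of $N$, the reduction of $P_0N$ also has rank $n$. The largest absolute value of an $n\times n$ minor is therefore $|\det g|$, both for $P_x(w)$ and for $P_{x'}(w)$. Thus $x'$ is separating.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo uniform}]
Let $x$ be a separating tuple of length $n+d$. For each subset $J\subset\{1,\dots,n+d\}$ with $n$ elements, let $P_J$ be the corresponding square submatrix of $P_x$. At every point of $Y(C)$ we have $\delta\le\max_J|\det P_J|\le\kappa^n$. Corollary \ref{coro corona}, applied on $Y$, gives functions $g_J$ with $\sum_Jg_J\det P_J=1$, whose norms are bounded in terms of $d$, $n$ and $\rho$.

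Let $Q_J$ be the $(n+d)\times n$ matrix whose rows indexed by $J$ form the adjugate of $P_J$, and whose other rows are zero. Then $Q=\sum_Jg_JQ_J$ satisfies $P_xQ=1$, and its entries are bounded in terms of $d$, $n$ and $\rho$. We take for $(y_i)$ the column of $Q$ indexed by $1\in G$.
\end{proof}

\section{Families of torsors}

\subsection{Boundedness}

We show that all the $G$-torsors on the fibres of a smooth proper morphism occur in one family with affinoid base. The Banach algebra $\Lambda$ in the proof is an instance of the ``products of points'' used to test quasi-compactness in the theory of diamonds \cite{Gle}; none of that theory is needed here.

\begin{theo}\label{theo bounded}
Let $X\to S$ be smooth and proper, with $S$ affinoid, and let $G$ be a finite group. There are an affinoid $S'$ over $S$ and a $G$-torsor $\mathcal Y$ on $X\times_SS'$ with the following property: for every $s\in S(C)$ and every $G$-torsor $Y$ on $X_s$, there is $s'\in S'(C)$ above $s$ such that $\mathcal Y_{s'}\simeq Y$.
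\end{theo}
\begin{proof}
Choose a set $\Sigma$ and pairs $(s_\alpha,Y_\alpha)_{\alpha\in\Sigma}$ representing all the isomorphism classes of pairs $(s,Y)$ as in the statement. Let $\Lambda$ be the Banach algebra of bounded functions $\Sigma\to C$, with the supremum norm. We give $A=\O(S)$ a residue norm and view $\Lambda$ as an $A$-algebra through $a\mapsto(a(s_\alpha))_\alpha$. We will first construct a torsor on $X_\Lambda$ whose fibre at each $\alpha$ is $Y_\alpha$.

Choose $V_i\Subset_SU_i$ as in Lemma \ref{lemm charts}, and let $z_i$ be a tuple of generators of $\O(U_i)$ over $A$ of spectral norm less than $1$ on $V_i$. For a nonempty set $I$ of indices, let $U_I$ and $V_I$ be the corresponding intersections. As $X$ is separated, $U_I$ is a closed subspace of the fibre product over $S$ of the $U_i$, $i\in I$. So $z_I=(z_i)_{i\in I}$ gives a presentation
\[
\O(U_I)=A\langle z_I\rangle/(F_1,\dots,F_l),
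\]
and the variables $z_I$ are topologically nilpotent in $\O(V_I)$.

\emph{Step 1: bounded families of functions.} Let
\[
\mathcal A_I\subset\prod_{\alpha\in\Sigma}\O(U_{I,s_\alpha})
\qquad\text{and}\qquad
\mathcal B_I\subset\prod_{\alpha\in\Sigma}\O\bigl(Y_\alpha|_{U_{I,s_\alpha}}\bigr)
\]
be the subrings of families whose spectral norms are bounded. Pullback along a finite surjective map preserves spectral norms, so $\mathcal B_I^G=\mathcal A_I$.

Pick $i\in I$. By Lemma \ref{lemm radius}, the toric affinoids $U_{i,s_\alpha}$ have radius at least some $\rho$ which does not depend on $\alpha$. Theorem \ref{theo uniform} thus provides, on each $Y_\alpha|_{U_{i,s_\alpha}}$, the same number of functions with the same bound. They define elements of $\mathcal B_I$ satisfying the hypothesis of Lemma \ref{lemm CHR}. Hence $\mathcal B_I$ is $G$-Galois over $\mathcal A_I$.

\emph{Step 2: restriction to the smaller charts.} Let $\mathcal P_I$ be the ring of bounded families $(H_\alpha)_{\alpha\in\Sigma}$ in $C\langle z_I\rangle$. By Lemma \ref{lemm lifts}, the natural map $\mathcal P_I\to\mathcal A_I$ is surjective, and its kernel is generated by the families $(F_{j,s_\alpha})_\alpha$. Collecting coefficients, we may write an element of $\mathcal P_I$ as a formal series $\sum_\nu\lambda_\nu z_I^\nu$, where $(\lambda_\nu)$ is a bounded family in $\Lambda$. Since $z_I^\nu$ tends to $0$ in $\O(V_I)$, the formula
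\[
\sum_\nu\lambda_\nu z_I^\nu\longmapsto\sum_\nu z_I^\nu\otimes\lambda_\nu
\]
defines a ring homomorphism $\mathcal P_I\to\O(V_I)\wotimes_A\Lambda$. It sends $(F_{j,s_\alpha})_\alpha$ to $F_j\otimes1=0$. It therefore induces a homomorphism
\[
\iota_I:\mathcal A_I\longrightarrow\O(V_I)\wotimes_A\Lambda .
\]
If $I\subset J$, then $\mathcal P_I\subset\mathcal P_J$, so $\iota_I$ and $\iota_J$ are compatible with the restriction maps. Moreover, evaluation at $\alpha$ sends $\iota_I((h_\beta)_\beta)$ to the restriction of $h_\alpha$ to $V_{I,s_\alpha}$.

Let $B_I$ be the base change of $\mathcal B_I$ along $\iota_I$. With the maps induced by restriction, the $B_I$ form a $G$-torsor on $X_\Lambda$. Its fibre at $\alpha$ is given by the algebras $\mathcal B_I\otimes_{\mathcal A_I}\O(V_{I,s_\alpha})$. Projection onto the factor $\alpha$ maps these algebras to the $\O(Y_\alpha|_{V_{I,s_\alpha}})$, equivariantly and compatibly with restriction. Equivariant maps of Galois algebras are isomorphisms, so the fibre at $\alpha$ is $Y_\alpha$.

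\emph{Step 3: descent to an affinoid base.} For a finite subset $\mu$ of the unit ball of $\Lambda$, let $\Lambda_\mu$ be the image of the homomorphism $A\langle t_\lambda:\lambda\in\mu\rangle\to\Lambda$ sending $t_\lambda$ to $\lambda$, with the quotient norm. It is an affinoid algebra. Each element of the unit ball of $\Lambda$ has norm at most $1$ in some $\Lambda_\mu$, so $\Lambda$ is the completed direct limit of the $\Lambda_\mu$. By Corollary \ref{coro spread}, our torsor comes from a torsor $\mathcal Y$ on $X\times_SS'$, where $S'=\Spa\Lambda_\mu$ for some $\mu$. Evaluation at $\alpha$ defines a point of $S'(C)$ above $s_\alpha$, and the fibre of $\mathcal Y$ at this point is $Y_\alpha$.
\end{proof}

\subsection{Rigidity}

The argument in this subsection is the classical one of \cite{LS57} and \cite[Exp.~X]{SGA1}. By a \emph{field-valued point} of $S$ we mean a map $\Spa(C',\O_{C'})\to S$, where $C'$ is any complete algebraically closed extension of $C$.

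\begin{lemm}\label{lemm components}
Let $g:Z\to S$ be smooth and proper. \'Etale locally on $S$, the space $Z$ is a finite disjoint union of spaces whose fibres at all field-valued points are nonempty and connected.
\end{lemm}
\begin{proof}
Let $\ell\ne p$ be a prime. The sheaf $g_*\F_\ell$ is locally constant of finite rank \cite[Corollary 6.2.3]{Hub96}, and its stalks are the algebras of locally constant functions on the geometric fibres \cite[Proposition 2.6.1]{Hub96}. Over a connected base on which this sheaf is constant, its primitive idempotents give the decomposition. Connectedness of a fibre is preserved by extension of the algebraically closed ground field \cite[\S3.2]{Con99}.
\end{proof}

\begin{prop}\label{prop rigid}
Let $X\to S$ be smooth and proper, with $S$ connected, and let $Y$ and $Y'$ be $G$-torsors on $X$. If $Y$ and $Y'$ are isomorphic on the fibre at one field-valued point of $S$, then they are isomorphic on the fibre at every field-valued point.
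\end{prop}
\begin{proof}
The space $Z=\underline{\mathrm{Isom}}_G(Y,Y')$ is finite \'etale over $X$, so it is smooth and proper over $S$. The torsors are isomorphic at $s$ exactly when $Z_s\to X_s$ has a section. Since \'etale maps are open and $S$ is connected, it suffices to show that this condition does not depend on $s$ \'etale locally on $S$.

By Lemma \ref{lemm components}, we may thus assume that $S$ is connected and that $X=\coprod X_i$ and $Z=\coprod Z_j$, where the $X_i$ and $Z_j$ have nonempty connected fibres. These spaces are then connected, and each $Z_j$ is finite \'etale of constant degree over one of the $X_i$. The map $Z_s\to X_s$ has a section if and only if every $X_i$ lies under some $Z_j$ of degree $1$. This does not involve $s$.
\end{proof}

\section{Applications to fundamental groups}

\subsection{Finiteness}

\begin{proof}[Proof of Theorem \ref{theo finite}]
Suppose first that $X$ is smooth, and apply Theorem \ref{theo bounded} with $S=\Spa C$. Every $G$-torsor on $X$ is a fibre of $\mathcal Y$. By Proposition \ref{prop rigid}, the fibres over a connected component of $S'$ are all isomorphic. The affinoid $S'$ has finitely many connected components, so $H^1(X,G)$ is finite.

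In general we may assume that $X$ is reduced. By resolution of singularities \cite[Theorem 5.2.2]{Tem12}, there is a proper surjective map $X'\to X$ with $X'$ smooth. A $G$-torsor on $X$ gives a $G$-torsor on $X'$, together with an isomorphism between its two pullbacks to $X''=X'\times_XX'$. There are finitely many such pairs up to isomorphism, because $H^1(X',G)$ is finite and $X''$ has finitely many connected components.

It remains to check that two torsors $Y_1$ and $Y_2$ which give isomorphic pairs are isomorphic. Let $Z=\underline{\mathrm{Isom}}_G(Y_1,Y_2)$. We are given an $X$-morphism $h:X'\to Z$ whose two pullbacks to $X''$ agree. Consequently, the preimage of $h(X')$ in $Z\times_XX'$ is the graph of $h$, which is open and closed. The map $Z\times_XX'\to Z$ is closed and surjective, so $h(X')$ is open and closed in $Z$. It has degree $1$ over $X$, as one sees after pullback to $X'$. It thus defines an isomorphism $Y_1\simeq Y_2$.

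Finally, finite \'etale covers of degree $n$ correspond to torsors under the symmetric group on $n$ letters.
\end{proof}

Taking $G=\mathrm{GL}_r(R)$, we obtain the following statement.

\begin{coro}
Let $X$ be a proper rigid space over $C$ and let $R$ be a finite ring. Up to isomorphism, there are finitely many \'etale local systems of free $R$-modules of rank $r$ on $X$.
\end{coro}

\subsection{Invariance in smooth proper families}

\begin{proof}[Proof of Theorem \ref{theo families}]
Assertion (1) is local on $S$ and is not affected by nilpotents, so we take $S$ affinoid and reduced. Let $\bar s$ be a geometric point, with field $C'$, and let $W$ run through its affinoid \'etale neighbourhoods. The image of $\varinjlim\O(W)$ is dense in $C'$. The infimum of the spectral norms of a function $h$ is $|h(\bar s)|$, because $\{|h|\le r\}$ is a neighbourhood of $\bar s$ whenever $r\in|C^\times|$ and $r>|h(\bar s)|$. Thus $C'$ is the completed direct limit of the $\O(W)$, and Corollary \ref{coro spread} gives
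\begin{equation}\label{eq stalk}
(R^1f_*G)_{\bar s}=\varinjlim_WH^1(X_W,G)=H^1(X_{\bar s},G).
\end{equation}
This set is finite, by Theorem \ref{theo finite} over the field $C'$.

Choose a connected $W$ and torsors $Y_1,\dots,Y_m$ on $X_W$ which represent the distinct elements of this set. By Proposition \ref{prop rigid}, they are pairwise nonisomorphic on every fibre. We must show that, after shrinking $W$, they represent all the torsors on every geometric fibre.

Apply Theorem \ref{theo bounded} to $X_W\to W$, obtaining an affinoid $W'$ and a torsor $\mathcal Y$. By Proposition \ref{prop rigid}, on each connected component of $W'$, either the fibres of $\mathcal Y$ are everywhere isomorphic to those of some $Y_i$, or they are nowhere isomorphic to those of any $Y_i$. Let $W''$ be the union of the components of the second kind.

Every torsor on $X_{\bar s}$ is isomorphic to the fibre of some $Y_i$. Hence the $C'$-affinoid $W''_{\bar s}$ has no $C'$-point, which means that $\O(W'')\wotimes_{\O(W)}C'=0$. This algebra is the completed direct limit of the $\O(W'')\wotimes_{\O(W)}\O(W_1)$, where $W_1$ runs through the affinoid \'etale neighbourhoods of $\bar s$ over $W$. A Banach algebra in which $1$ has norm less than $1$ is zero. So $W''\times_WW_1$ is empty for some $W_1$. It follows that at every point of $W_1(C)$, every $G$-torsor on the fibre is isomorphic to one of the $Y_i$.

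Now let $\bar w$ be any geometric point of $W_1$, and let $Y$ be a torsor on $X_{\bar w}$. By \eqref{eq stalk}, $Y$ extends over a connected affinoid \'etale neighbourhood $W_2$ of $\bar w$. At a point of $W_2(C)$, this extension is isomorphic to some $Y_i$. By Proposition \ref{prop rigid}, the same holds at $\bar w$. The map from the constant sheaf $\{1,\dots,m\}$ to the restriction of $R^1f_*G$ to $W_1$ is therefore bijective on stalks. This proves (1).

For (2), Lemma \ref{lemm components} shows that the number of connected components of the fibres of each $Y_i\to W$ is constant. Together with (1), this shows that the existence of a connected $G$-torsor on $X_{\bar s}$ is a locally constant condition on $\bar s$. Since $S$ is connected, all the groups $\pi_1(X_{\bar s})$ have the same finite quotients. They are small by Theorem \ref{theo finite}, and small profinite groups with the same finite quotients are isomorphic \cite[Proposition 16.10.7]{FJ08}.
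\end{proof}

\begin{coro}\label{coro algebraic}
Let $X\to S$ be smooth and proper, with $S$ connected and with connected geometric fibres. Suppose that, for some $s\in S(C)$, the fibre $X_s$ is the analytification of an algebraic variety. Then $\pi_1(X_{\bar s})$ is the profinite completion of a finitely presented group for every geometric point $\bar s$.
\end{coro}
\begin{proof}
For the algebraic fibre, this follows from rigid GAGA, the Lefschetz principle and Riemann's existence theorem. Theorem \ref{theo families} transfers it to the other fibres.
\end{proof}

\begin{rema}\label{rema limits}
If $\pi_1(X)$ is topologically generated by $N$ elements, then $H^1(X,G)$ has at most $|G|^N$ elements for every $G$. Our proof gives no such estimate, because we do not control the number of connected components of $S'$ in Theorem \ref{theo bounded}. Finite generation for an arbitrary proper $X$ is therefore left open. The proof also needs $C$ to have characteristic zero, since Artin--Schreier covers contradict Proposition \ref{prop split} in characteristic $p$.
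\end{rema}

\end{document}
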